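# The central limit theorem in $L^1$ on amenable Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem in total variation for centered random walks with a density on every connected amenable Lie group, with no restriction on the volume growth. Besides its Gaussian part, a walk remembers exactly one further piece of data: a finite family of probability measures, which we call angular laws. These define a mass function, and the walk is asymptotic in $L^1$ to convolution powers of the mass function times a heat kernel. We deduce a necessary and sufficient condition for two walks to be asymptotically close. On the Iwasawa group of a noncompact symmetric space, the heat kernel of the distinguished Laplacian attracts all normalized symmetric walks if and only if the space is split.

## 1. Introduction

The heat kernel owes much of its importance to its universality. On $\mathbb R^d$ it governs the long-time behavior of all integrable solutions to the heat equation. It also governs all centered random walks with finite variance. The strong form of the second statement is due to Prokhorov [Pro52].

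**Theorem 1.1.** *Let $\mu$ be a probability density on $\mathbb R^d$ with mean $0$ and covariance $2I$, and let $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. Then the convolution powers $\mu^n$ satisfy $\|\mu^n-G_n\|_1\to0$.*

Following Vázquez [Vaz22], Anker, Papageorgiou and Zhang [APZ23] studied the first statement on a symmetric space $\mathbb X$ of noncompact type. It fails in general for the Laplace–Beltrami operator. For the distinguished Laplacian on the Iwasawa group $S=NA$, they recovered a Euclidean behavior: solutions are asymptotic in $L^1$ to a mass function times the heat kernel. This suggests asking whether the central limit theorem itself holds on $S$, and on other groups of exponential growth. More generally, when do two probability measures on a Lie group have asymptotically the same convolution powers?

Tutubalin [Tut64] asked the last question for nilpotent groups, with a weaker distance, and Bénard and Breuillard [BB23] answered it. On groups of polynomial growth, limit theorems for centered walks are due to Raugi [Rau79] and Alexopoulos [Ale02]. On amenable groups of exponential growth, the results known to us concern coarser quantities or particular groups. They include:

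- weak limit theorems on the affine group [Gri74] and for Brownian motion on Sol [BSW12];
- quasi-local theorems on the affine group [KMM17];
- estimates of return probabilities [Var21];
- diffusive bounds for the displacement [BTZ26].

Here we determine the asymptotic law of the walk in $L^1$ on every connected amenable Lie group $G$, in particular on every connected solvable one.

Let $|g|$ be the distance from $g$ to $e$ in a left-invariant Riemannian metric. A probability measure $\mu$ on $G$ is *admissible* if

- it has a density, which is bounded below on a neighborhood of $e$;
- $\int|g|^p\,d\mu(g)<\infty$ for some $p>2$;
- it is *centered*: $\int\ell\,d\mu=0$ for every continuous homomorphism $\ell:G\to\mathbb R$.

A *centered Laplacian* is a left-invariant elliptic operator $\sum X_i^2+X_0$ whose heat kernel $p_t$, regarded as a probability measure, is centered. Then $p_1$ is admissible.

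To state the results we need a quotient of $G$, constructed in Sect. 2.1:
$$\bar G=\Big(\prod_{\chi\in\mathcal R}N_\chi\Big)\rtimes Q .$$
Here $Q$ has polynomial growth, and $\mathcal R$ is a finite set of homomorphisms $Q\to\mathbb R$, one on each ray of roots of $G$. The group $N_\chi$ is simply connected and nilpotent, possibly trivial, and it is contracted by every $q$ with $\chi(q)<0$. We denote by $y^\chi(g)$ the $N_\chi$-component of the image of $g\in G$, and by $\mu_Q$ the image of $\mu$ in $Q$.

**Theorem 1.2.** *Let $\mu$ be an admissible measure on a connected amenable Lie group $G$.*

(i) *For each $\chi\in\mathcal R$, the limit*
$$\omega_\chi^\mu(B)=\lim_{n\to\infty}\mu^n\{g: y^\chi(g)\in B\}$$
*exists, uniformly over the $Q$-invariant Borel sets $B\subset N_\chi$. We call $\omega^\mu_\chi$ an angular law of $\mu$.*

(ii) *There is a centered Laplacian on $G$ such that $\|\mu_Q^n-(p_n)_Q\|_1\to0$. For any such Laplacian, the mass function*
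$$M(g)=\prod_{\chi\in\mathcal R}\frac{d\omega_\chi^\mu}{d\omega_\chi^{p_1}}\big(y^\chi(g)\big)$$
*is well defined. If $M_k=\min\{M,R_k\}$, where $R_k\to\infty$ slowly enough, then*
$$\lim_{L\to\infty}\ \limsup_{n\to\infty}\ \big\|\mu^n-(M_k\,p_k)^{*L}\big\|_1=0,\qquad k=\lfloor n/L\rfloor. \tag{1.1}$$

(iii) *If the root spaces on distinct rays commute, then $\|\mu^n-M_n\,p_n\|_1\to0$.*

The angular laws are the only obstruction to universality.

**Theorem 1.3.** *Let $\mu,\nu$ be admissible measures on a connected amenable Lie group. Then $\|\mu^n-\nu^n\|_1\to0$ if and only if*
$$\|\mu_Q^n-\nu_Q^n\|_1\to0\qquad\text{and}\qquad\omega_\chi^\mu=\omega_\chi^\nu\quad\text{for all }\chi\in\mathcal R.$$

**Remark 1.4.** If $Q$ is a vector group, the first condition says that $\mu_Q$ and $\nu_Q$ have the same covariance. On the group of maps $x\mapsto ax+b$ with $a>0$, we may take $p_t$ symmetric, and Theorem 1.2 reads
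$$\|\mu^n-(1+\theta\operatorname{sgn}b)\,p_n\|_1\to0$$
for a constant $\theta=\theta(\mu)$. On Sol there are two such factors. On the Iwasawa group of $\mathbb H^d(\mathbb R)$, the mass function is a function on the sphere $\mathbb S^{d-2}$.

Let us return to $S=NA$. Let $\widetilde h_t$ be the heat kernel of the distinguished Laplacian, multiplied by the right Haar measure. It is a symmetric probability measure, and its $A$-marginal is Gaussian with covariance $2tI$, see [APZ23, Sect. 4]. We call $\mathbb X$ *split* if all its roots have multiplicity one, that is, if its isometry group is a normal real form.

**Theorem 1.5.** *Consider the admissible measures $\mu$ on $S$ whose $A$-marginal has covariance $2I$. Theorem 1.2 holds for them with $p_t=\widetilde h_t$, and $M$ has one factor for each simple root. Moreover,*
$$\|\mu^n-\widetilde h_n\|_1\to0$$
*for all symmetric $\mu$ in this class if and only if $\mathbb X$ is split.*

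**Remark 1.6.** The component $y^\chi$ of the walk is produced by the few steps near the time when $\chi$ is maximal. These steps are never averaged, which explains the angular laws. Commutators also depend on secondary local maxima, and the power $L$ in (1.1) takes these into account. We obtain no rate of convergence, and we do not treat non-centered walks.

The dominant role of the maximum is classical on the affine group [Gri74]. The Brownian functionals of Sect. 4.1 are of the kind met in [BBO05]. The main new step is Proposition 4.1, which reduces the problem on $G$ to the problem on $\bar G$.

Section 2 collects the tools and treats the quotient $Q$. In Sect. 3 we construct the angular laws and prove the limit theorem on $\bar G$. In Sect. 4 we pass to $G$ and prove the three theorems.

We write $\|\cdot\|_1$ for the total variation norm, and $\lambda_n\approx\lambda_n'$ if $\|\lambda_n-\lambda'_n\|_1\to0$. The translates of a measure $\lambda$ are $b\lambda$ and $\lambda b$, and $\check\lambda$ is its image under inversion. The notation $A\lesssim B$ means $A\le CB$ for a constant $C$.

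## 2. Preliminaries

### 2.1. Amenable Lie groups

A connected Lie group $G$ is amenable when its Levi subgroups are compact. The maximal compact subgroup $\mathbb T$ of its nilradical is a central torus. An admissible $\mu$ dominates a multiple of $\mu_0*\kappa$, where $\mu_0$ is a probability on $G$ and $\kappa$ is a probability density on $\mathbb T$. The factors $\kappa$ commute with everything, so $\mu^n$ is asymptotic to its average over $\mathbb T$.

We therefore define all objects on $G/\mathbb T$, and it is enough to prove the theorems there. From now on $\mathbb T$ is trivial. Then $G$ has a faithful finite-dimensional real representation $\tau$, by Malcev's theorem [Hoc65, Chap. XVIII].

In an irreducible representation, $G$ acts by similarities with ratio $e^{\lambda(g)}$, where $\lambda:G\to\mathbb R$ is a homomorphism. Let $\mathcal E$ consist of $0$ and of the $\lambda$ attached to the composition factors of $\mathrm{Ad}$ and $\tau$. The nonzero ones coming from $\mathrm{Ad}$ are the *roots*, and form a set $\Sigma$. Let $\mathcal R\subset\Sigma$ contain one root from each ray $\mathbb R_{>0}\alpha$, $\alpha\in\Sigma$. Let $\mathfrak a$ be the dual of the span of $\Sigma$, and let $a:G\to\mathfrak a$ be the evaluation map.

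Fix $Z\in\mathfrak g$ on which the elements of $\mathcal E+\mathcal E$ have distinct derivatives. If $V$ is $\mathfrak g$ or the space of $\tau$, let $V_\lambda$ be the sum of the generalized eigenspaces of $Z$ whose eigenvalues have real part $d\lambda(Z)$. Then
$$V=\bigoplus_\lambda V_\lambda,\qquad\mathfrak g_\alpha V_\lambda\subset V_{\alpha+\lambda}. \tag{2.1}$$
We use the following subalgebras:

- $\mathfrak h=\mathfrak g_0$;
- $\mathfrak e_\chi$, the sum of the $\mathfrak g_\alpha$ with $\alpha$ on the ray of $\chi$;
- $\mathfrak e$, generated by all the $\mathfrak e_\chi$;
- $\mathfrak d$, the ideal of $\mathfrak e$ generated by the $[\mathfrak e_\chi,\mathfrak e_{\chi'}]$ with $\chi\neq\chi'$.

The last two are normalized by $\mathfrak h$, so they are ideals of $\mathfrak g$. Let $H,E_\chi,E,D$ be the corresponding connected Lie groups, and set $Q=G/E$ and $\bar G=G/D$. For $A\in\mathfrak a$, let $\Delta_A$ be the automorphism of $\mathfrak e$ which multiplies $\mathfrak e\cap\mathfrak g_\alpha$ by $e^{\alpha(A)}$.

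**Lemma 2.1.**

(i) *$E$ is closed, nilpotent and simply connected, and $Q$ has polynomial growth.*

(ii) *For $h\in H$ we have $\mathrm{Ad}(h)|_{\mathfrak e}=\Delta_{a(h)}U(h)$, with $\|U(h)^{\pm1}\|\lesssim(1+|h|_H)^C$.*

(iii) *If $z\in H\cap E$, then $z\in D$ and $\|\log z\|\lesssim(1+|z|_H)^C$.*

(iv) *$\bar G=(\prod_\chi N_\chi)\rtimes Q$, where $N_\chi$ is the image of $E_\chi$.*

*Proof.* By (2.1), $\mathfrak e$ kills every composition factor of $\tau$, so $\tau(E)$ is unipotent. The composition factors of $\mathfrak g/\mathfrak e$ have ratio $1$, so $Q$ has polynomial growth [Gui73]. This gives (i).

On $V_\lambda$, the matrices $e^{-\lambda(h)}h$, $h\in H$, are block triangular with orthogonal diagonal blocks. They therefore grow polynomially in $|h|_H$. This gives (ii).

The algebra $\mathfrak e/\mathfrak d$ is generated by the images of the $\mathfrak e_\chi$. These commute and have disjoint sets of weights, so $\mathfrak e/\mathfrak d$ is their direct sum. In particular $\mathfrak e\cap\mathfrak h\subset\mathfrak d$.

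If $z\in H\cap E$, then all $\lambda(z)$ vanish, so $\|\tau(z)\|\lesssim(1+|z|_H)^C$. Since $\log\tau(z)$ is a fixed polynomial in $\tau(z)$, it obeys a similar bound and preserves each $V_\lambda$. Thus $\log z\in\mathfrak e\cap\mathfrak h$. This proves (iii), and (iv) follows from $G=EH$. ∎

We identify simply connected nilpotent groups with their Lie algebras. By the Campbell–Hausdorff formula, $\|x_1\cdots x_n\|\lesssim s+s^C$, where $s=\sum\|x_i\|$. Consequently
$$|h|+\log(1+\|x\|)\lesssim1+|(x,h)|\qquad\text{in }E\rtimes H. \tag{2.2}$$
Both (2.2) and Lemma 2.1(ii) also hold in $\bar G$, with $Q$ in place of $H$.

### 2.2. Random walks on groups of polynomial growth

The group $Q$ is unimodular, and its balls of radius $r\ge1$ have volume comparable to $r^{d_Q}$ [Gui73]. In this subsection $\mu$ is admissible on $Q$, and $q_i=X_1\cdots X_i$ is the associated walk. The next two results are essentially known for compactly supported densities [Ale02]. We prove them under our moment assumption.

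**Lemma 2.2.**

(i) *$\mathbb P(\max_{i\le n}|q_i|>R\sqrt n)\lesssim R^{-1}$ for $n,R\ge1$. The upper limit of this probability as $n\to\infty$ is $O(R^{-3})$.*

(ii) *If $|b_n|=o(\sqrt n)$, then $b_n\mu^n\approx\mu^n\approx\mu^nb_n$.*

*Proof.* Let $\pi$ be the right regular representation on real $L^2(Q)$. Put $P=\int\pi\,d\mu$ and $[f]=\sup_{|x|\le1}\|\pi(x)f-f\|_2$. The function $x\mapsto\|\pi(x)f-f\|_2$ is subadditive. So it is at most $(1+|x|)[f]$, and its mean square near $e$ controls $[f]^2$. Hence
$$\|f\|_2^2-\|Pf\|_2^2=\tfrac12\iint\|\pi(x)f-\pi(y)f\|_2^2\,d\mu(x)\,d\mu(y)\gtrsim[f]^2. \tag{2.3}$$

We also need the inequality $|\langle Pf-f,g\rangle|\lesssim[f][g]$, cf. [Dun07]. Assume $[f][g]=1$. Then $F(x)=\langle\pi(x)f-f,g\rangle$ satisfies
$$|F(xy)-F(x)-F(y)|\le(1+|x|)(1+|y|). \tag{2.4}$$
On the unit ball, $F$ is within a uniformly bounded distance of some continuous homomorphism $\ell$. Suppose not. Subtracting the nearest homomorphism and normalizing, we find functions $F_j$ of supremum norm $1$ on this ball, at distance $1$ from all homomorphisms, which satisfy (2.4) with a factor $\epsilon_j\to0$. We have $|F_j(x)|\le1/k+4\epsilon_j$ for $|x|\le1/k$. So a subsequence converges locally uniformly to a continuous homomorphism, which is absurd. Iterating (2.4) now gives $|F-\ell|\lesssim(1+|x|)^2$, and the inequality follows by integration against $\mu$.

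Combining it with (2.3), we get
$$|\langle P^nf-f,f\rangle|\lesssim[f]\sum_{k<n}[P^kf]\lesssim\sqrt n\,[f]\,\|f\|_2 .$$
For $f=(r-|x|)_+$ we have $[f]\lesssim\|f\|_2/r$, and this yields $\mathbb P(|q_n|>2r)\lesssim\sqrt n/r$. Ottaviani's inequality gives the first claim in (i). For the second, apply the first at three successive exit times, using $\max_{i\le n}|X_i|=o(\sqrt n)$ in probability.

For (ii), choose a bounded density $f_0$ with $\|f_0-\mu\|_1\le\epsilon$, and put $f_n=f_0*\mu^n$. We use Nash's argument. Averaging over a ball of radius $r\geq1$ gives $\|f_m\|_2\lesssim r[f_m]+r^{-d_Q/2}$. By (2.3) for $\check\mu$, some $m\in[n,2n)$ satisfies $[f_m]\lesssim\|f_n\|_2/\sqrt n$. With $r=\eta\sqrt n$, we obtain
$$\|f_{2n}\|_2\le C\eta\|f_n\|_2+C_\eta n^{-d_Q/4}.$$
Taking $\eta$ small gives $\|f_n\|_2\lesssim n^{-d_Q/4}$.

Consequently, some $m\in[n/3,n)$ satisfies $\|f_mb_n-f_m\|_2=o(n^{-d_Q/4})$. Use the Cauchy–Schwarz inequality on the ball of radius $R\sqrt n$, and (i) outside it. This gives $\|\mu^{m+1}b_n-\mu^{m+1}\|_1\le2\epsilon+o(1)$. Convolving on the left with $\mu^{n-m-1}$ proves the claim for right translations. For left translations, apply it to $\check\mu$. ∎

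**Proposition 2.3.** *There is a centered Laplacian on $Q$ such that $\mu^n\approx p_n$.*

*Proof.* By [Cor08, Lemma 2.2] or [Los20], $Q$ acts properly and cocompactly on a simply connected nilpotent group $\mathsf U$ by affine maps $x\mapsto u(q)\,k(q)(x)$, where $k(Q)$ is dense in a compact group $K$ of automorphisms. As $Q$ is connected and $\mathsf U$ is contractible, the action is transitive. Split the lower central series $K$-invariantly as $\mathfrak u_1\oplus\mathfrak u_2\oplus\cdots$. The components of $u(q)$ satisfy $\|u_j(q)\|\lesssim(1+|q|)^j$ [Gui73].

In any finite-dimensional orthogonal representation of $K$, the operator $\int k\,d\mu$ is a strict contraction on the complement of the invariant vectors. The invariant component of $u_1$ is a homomorphism, so it has mean zero. Thus the mean of the affine action on $\mathsf U/[\mathsf U,\mathsf U]$ has a fixed point. Moving the origin, we may assume $\int u_1\,d\mu=0$.

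Define left-invariant operators on $\mathsf U$ by
$$\mathcal L_0=\int\big(\tfrac12u_1^2+u_2\big)\,d\mu,\qquad\mathcal L_1=\int_Kk\mathcal L_0\,dk .$$
Let $\mathcal L$ be $\mathcal L_1$ plus $K$-invariant sums of squares of bases of the $\mathfrak u_j$, $j\ge2$. It is elliptic and $Q$-invariant. For $t\le n$, the $\mathfrak u_j$-component of its diffusion $B_t$ is $O(n^{j/2})$ in every $L^p$, being a sum of iterated integrals.

Fix $f\in C_c^\infty$, and put
$$f_n(x)=f(n^{-1/2}x_1,n^{-1}x_2,\dots),\qquad F_t(x)=\mathbb Ef_n(xB_t).$$
By the moment bounds, a left-invariant derivative of $F_t$ of weighted order $j$ is $O(n^{-j/2})$, uniformly for $t\le n$. The points $z_i=q_i\cdot e$ satisfy $z_{i+1}=z_i\,k(q_i)(u(X_{i+1}))$. Taylor's formula and the moment assumption give, uniformly in $i<n$,
$$\mathbb E\big[F_{n-i-1}(z_{i+1})-F_{n-i}(z_i)\big]=\mathbb E\big[(k(q_i)\mathcal L_0-\mathcal L_1)F_{n-i}(z_i)\big]+o(1/n).$$
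Replacing $z_i$ by $z_{i-l}$ on the right costs $O_l(n^{-3/2})$. Given the first $i-l$ steps, the mean of $k(q_i)\mathcal L_0$ tends uniformly to $\mathcal L_1$ as $l\to\infty$. Summing over $i$, we get
$$\mathbb Ef_n(z_n)-\mathbb Ef_n(B_n)\to0. \tag{2.5}$$

Lift $\mathcal L$ to a left-invariant elliptic operator on $Q$, by adding squares of vector fields tangent to the compact stabilizer. Its diffusion has displacement $O(\sqrt t)$, so it is centered.

By Lemma 2.2(ii), $\mu^n$ and $p_n$ change little under right convolution with the normalized function $(\delta\sqrt n-|x|)_+$, when $\delta$ is small. It is therefore enough to test $\mu^n-p_n$ against bounded functions with Lipschitz constant $O(n^{-1/2})$. Up to $o(1)$, these descend to $\mathsf U$. After rescaling they are asymptotically equicontinuous on compact sets. Hence (2.5) and tightness complete the proof. ∎

An element of $Q$ which barely moves the origin may still rotate a large ball. The next lemma lets us imitate this rotation with an element of length $o(\sqrt m)$.

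**Lemma 2.4.** *Let $R,\eta>0$. Every sequence of integers $m\to\infty$ has a subsequence with the following property. There are $\delta_0>0$ and Borel maps $b\mapsto b^\flat$, defined for $|b|\le\delta_0\sqrt m$, such that $\sup_b|b^\flat|=o(\sqrt m)$ and*
$$d(bc,b^\flat c)\le\eta\sqrt m\qquad\text{whenever }|c|\le R\sqrt m .$$

*Proof.* Consider the distance $\sup_{|c|\le R\sqrt m}d(bc,b'c)/\sqrt m$. Let $n_m(j)$ be the largest cardinality of an $\eta$-separated subset of $\{|b|\le\sqrt m/j\}$. These numbers are uniformly bounded. Indeed, an isometry is determined up to $\eta$ by the approximate images of the points of a net, and the nets have bounded cardinality by polynomial growth.

Along a subsequence, each $n_m(j)$ is eventually equal to some $n(j)$. The sequence $n(j)$ is nonincreasing, hence constant for $j\ge j_0$. For such $j$ and large $m$, a largest separated subset of $\{|b|\le\sqrt m/j\}$ is thus $\eta$-dense in $\{|b|\le\sqrt m/j_0\}$. Take $\delta_0=1/j_0$ and let $j\to\infty$ slowly. ∎

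### 2.3. Fluctuations of real walks and of Brownian motion

Let $S_i$ be a centered real random walk with a density and finite variance, and let $A_m=\{S_1<0,\dots,S_m<0\}$. We use the following classical facts, see [Bol76] and [AGKV05, Sect. 2].

**(F1)** For $x\ge0$, the probability $\mathbb P(\max_{1\le i\le m}S_i<x)$ is $O((1+x)/\sqrt m)$. For fixed $x$ it is equivalent to $V(x)/\sqrt m$. Here $V(x)$ is comparable to $1+x$, and $\mathbb E[V(-S_l);A_l]=V(0)$.

**(F2)** Conditioned on this event, for fixed $x$, the process $-S_{\lfloor mt\rfloor}/\sqrt m$ converges in law to a Brownian meander. The limit depends only on the variance.

By (F1) and Scheffé's lemma, the law of the first $l$ steps given $A_m$ converges in total variation as $m\to\infty$.

Let $w$ be a nondegenerate Brownian motion in $\mathfrak a$ on $[0,1]$. We say that a time $t$ *sees* an open cone $O$ if, for all $v_1,\dots,v_l\in O$ and $\epsilon>0$, there are $c>0$ and $t<t_1<\dots<t_l<t+\epsilon$ with
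$$|c(w(t_i)-w(t))-v_i|<\epsilon\qquad\text{for all }i.$$
For $t=1$ we use increasing times in $(1-\epsilon,1)$.

**Lemma 2.5.** *Almost surely, every rational time sees $\mathfrak a$. For a given linear form $\beta\ne0$, almost surely every local maximum of $\beta\circ w$ in $(0,1)$ sees $\{\beta<0\}$.*

*Proof.* Countably many choices of $(v_i)$ and $\epsilon$ suffice. For fixed $t$, the required event with $t_i=t+i/j$ and $c=\sqrt j$ has a positive probability independent of $j$. By Blumenthal's law it occurs for infinitely many $j$. The case $t=1$ follows by time reversal.

Each local maximum is the maximum over a rational interval. After that time, $-\beta\circ w$ evolves as a rescaled meander [Den84], whose law is equivalent to that of the three-dimensional Bessel process [Imh84]. The transversal part of $w$ is an independent Brownian motion. The same scaling and zero-one argument applies. ∎

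In particular, the maxima of the functions $\chi\circ w$, $\chi\in\mathcal R$, occur at distinct times.

## 3. Asymptotic convergence when the root subgroups commute

In this section $\mu,\nu$ are admissible measures on $\bar G$ with $\mu_Q^n\approx\nu_Q^n$. The choice $\nu=\mu$ is allowed. Their images in $\mathfrak a$ have the same covariance, and the pair $\check\mu,\check\nu$ satisfies the same assumptions.

We write $X_i=(x_i,s_i)$ for the steps and $(y_n,q_n)$ for the position of the walk, so that
$$y_n^\chi=\prod_{i=1}^n\big(q_{i-1}\cdot x_i^\chi\big).$$

### 3.1. Walks conditioned to stay in a half-space

A uniformly bounded sequence of Borel functions $\Psi_n$ on $Q^{\{0,\dots,n\}}$ is *tame* if $\Psi_n(w_n)-\Psi_n(w_n')\to0$ whenever $\max_id(w_n(i),w'_n(i))=o(\sqrt n)$. We denote the path $(q_i)_i$ by $q_\bullet$.

**Lemma 3.1.** *If $\Psi_n$ is tame and $|b_n|=o(\sqrt n)$, then $\mathbb E_\mu\Psi_n(b_nq_\bullet)-\mathbb E_\nu\Psi_n(q_\bullet)\to0$.*

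*Proof.* Cut $[0,n]$ into $K$ nearly equal intervals. On each of them, replace the path by its value at the right endpoint. By the $R^{-3}$ bound in Lemma 2.2(i), the error vanishes as $n\to\infty$ and then $K\to\infty$. For fixed $K$, the two joint laws of these $K$ values are asymptotic in total variation, by Lemma 2.2(ii) and our assumption. ∎

Fix $\chi\in\mathcal R$, put $S_i=\chi(q_i)$, and define $A_m$ as in Sect. 2.3.

**Lemma 3.2.**

(i) *Given $A_m$, the variable $y_m^\chi$ of the $\mu$-walk converges in law to a measure $\rho_\chi^\mu$. This measure dominates a multiple of the Haar measure near $e$.*

(ii) *If $\phi$ is bounded and continuous, $\Psi_m$ is tame and $c\in Q$, then*
$$\mathbb E_\mu\big[\phi(y_m^\chi)\Psi_m(cq_\bullet)\,\big|\,A_m\big]-\rho_\chi^\mu(\phi)\,\mathbb E_\nu\big[\Psi_m(q_\bullet)\,\big|\,A_m\big]\to0 .$$

*Proof.* *Step 1: tightness.* If an event $B$ depends only on the steps with index in $[2^j,2^{j+1})\cap[1,m]$, then
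$$\mathbb P(B\mid A_m)\lesssim\mathbb P(B)^{1/2}. \tag{3.1}$$
Indeed, put $l=2^j-1$ and $l'=2^{j+1}-1$. If $l'>m/2$, use $\mathbb P(B\cap A_m)\le\mathbb P(A_l)\mathbb P(B)$. Otherwise (F1) gives
$$\sqrt m\,\mathbb P(B\cap A_m)\lesssim\mathbb E\big[1+|S_l|+|S_{l'}-S_l|\,;A_l\cap B\big]\lesssim\mathbb P(B)+\mathbb P(B)^{1/2}.$$

Let $m'\le m$. Apply (3.1) and Lemma 2.2(i) to each dyadic interval up to $m'$, with threshold $R\,2^{j/4}m'^{1/4}$. After summation,
$$\mathbb P\big(\max_{i\le m'}|q_i|>R\sqrt{m'}\ \big|\ A_m\big)\lesssim R^{-1/2}. \tag{3.2}$$

*Step 2: proof of (i).* Fix $\kappa>0$ with $p(\frac12-2\kappa)>1$. We claim that
$$|X_i|\le i^{1/2-2\kappa},\qquad|q_i|\le i^2,\qquad S_i\le-i^{1/2-\kappa}\qquad(l\le i\le m),$$
with conditional probability tending to $1$ as $m\to\infty$ and then $l\to\infty$.

The first two bounds follow from (3.1), (3.2) and Markov's inequality. The third follows from (F2) for $i>m/2$. For $i\le m/2$, apply the Markov property at the first failure in $[2^j,2^{j+1})$. By (F1), such a failure has conditional probability $O(2^{-j\kappa})$. This proves the claim.

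By (2.2) and Lemma 2.1(ii), these bounds imply $\|q_{i-1}\cdot x_i^\chi\|\lesssim\exp(-c\,i^{1/2-\kappa})$ for $i>l$, with $c>0$. Hence $(y_l^\chi)^{-1}y_m^\chi$ is close to $e$ with high conditional probability. Since $y_l^\chi$ converges in law for fixed $l$, so does $y_m^\chi$.

The event $A_m$ contains the event that $S_1<0$ and $S_i<S_1$ for $1<i\le m$. Moreover $\mathbb P(A_{m-1})/\mathbb P(A_m)\to1$. Therefore
$$\rho_\chi^\mu(B)\ge\int_{\chi(s)<0}\rho_\chi^\mu\{y:x^\chi(s\cdot y)\in B\}\,d\mu(x,s).$$
So the support of $\rho_\chi^\mu$ is stable under a contraction $s$, and it contains $e$. The same inequality then gives the lower bound near $e$.

*Step 3: proof of (ii).* Fix a tolerance $\epsilon$. It is enough to show that every subsequence has a further subsequence along which the upper limit of the absolute difference is $O(\epsilon)$. By Step 2 we may replace $y_m^\chi$ by $y_l^\chi$, with $l$ large and fixed. We make the following choices in order.

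- By (3.2), choose $R$ so that $\max|q_i|\le R\sqrt m/2$ with conditional probability at least $1-\epsilon$.
- Choose $\eta$ so that, for large $m$, moving a path by $2\eta\sqrt m$ changes $\Psi_m$ by at most $\epsilon$.
- Take a subsequence and $\delta_0\le\eta$ from Lemma 2.4.
- By (3.2), choose $\delta\in(0,1)$ so that, with $m'=\lfloor\delta m\rfloor$, we have $\max_{i\le m'}|q_i|\le\delta_0\sqrt m/2$ with conditional probability at least $1-\epsilon$.

Put $b=cq_{m'}$ and $\theta_i=q_{m'}^{-1}q_{m'+i}$. Up to an error $O(\epsilon)$, we may replace the path $cq_i$ by $b^\flat\theta_{(i-m')_+}$.

Given $A_m$ and the first $m'$ steps, $\theta$ is a walk conditioned on $\{\max_{i\le m-m'}\chi(\theta_i)<u\sqrt m\}$, where $u=-S_{m'}/\sqrt m$. Let $u$ range over a compact subset of $(0,\infty)$. By Donsker's theorem, this event has probability bounded below, and its indicator can be approximated in $L^1$ by tame functions. Lemma 3.1 then shows that the conditional expectation of $\Psi_m$ is $\Gamma_m(u)+o(1)$, uniformly in $b^\flat$ and $u$, where
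$$\Gamma_m(u)=\mathbb E_\nu\Big[\Psi_m\big(q_{(\bullet-m')_+}\big)\ \Big|\ \max_{i\le m-m'}\chi(q_i)<u\sqrt m\Big].$$

By Donsker's theorem again, the $\Gamma_m$ are asymptotically equicontinuous on such compact sets. By (F2), $u$ converges in law to a positive variable $u_\delta$, and is asymptotically independent of $y_l^\chi$. The first expectation in (ii) is therefore
$$\rho_\chi^\mu(\phi)\,\mathbb E\Gamma_m(u_\delta)+O(\epsilon)+o(1).$$
We may make the same choices for $\nu$. The argument with $\phi=1$ and $c=e$ then identifies the second expectation with $\mathbb E\Gamma_m(u_\delta)$, up to the same errors. ∎

### 3.2. Decomposition at the maxima

Let $T_\chi$ be the time at which $\chi(q_i)$, $0\le i\le n$, is maximal. Put
$$\xi_n^\chi=q_{T_\chi}^{-1}\cdot y_n^\chi,\qquad\xi_n=(\xi_n^\chi)_\chi,\qquad\mathbf q_n=\big((q_{T_\chi})_\chi,\,q_n\big).$$
For $\mathbf c\in Q^{\mathcal R}$, write $\mathbf q_n\mathbf c=((q_{T_\chi}c_\chi)_\chi,q_n)$.

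Let $\sigma_\chi^\mu$ be the law of $(\xi^-)^{-1}\xi^+$, where $\xi^-,\xi^+$ are independent with laws $\rho_\chi^{\check\mu},\rho_\chi^\mu$. Let $\sigma^\mu=\bigotimes_\chi\sigma_\chi^\mu$, and let $\Pi_n$ be the law of $\mathbf q_n$ for the $\nu$-walk.

**Proposition 3.3.** *The measure $\sigma^\mu$ is absolutely continuous. For every $\mathbf c$, the law of $(\xi_n,\mathbf q_n\mathbf c)$ for the $\mu$-walk is asymptotic in total variation to $\sigma^\mu\otimes\Pi_n$.*

*Proof.* *Step 1: one maximum.* Fix $\chi$ and write $T=T_\chi$. Given $T=t$, consider the walks with steps $X_{t+1},\dots,X_n$ and $X_t^{-1},\dots,X_1^{-1}$. They are independent, and conditioned on $A_{n-t}$ and $A_t$ respectively. If $\xi^+,\xi^-$ are their final $N_\chi$-components, then $\xi_n^\chi=(\xi^-)^{-1}\xi^+$.

By (F1), $\mathbb P(T=t)\sim C/\sqrt{t(n-t)}$ as $t,n-t\to\infty$. Summing over $t$ gives $C=1/\pi$. So the laws of $T$ for $\mu$ and $\nu$ are asymptotic in total variation. Apply Lemma 3.2 to each half in turn, approximating functions of $(\xi^-,\xi^+)$ by sums of products. We obtain
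$$\mathbb E_\mu\big[\phi(\xi_n^\chi)\Psi_n(c^{-1}q_T^{-1}q_\bullet)\big]-\sigma_\chi^\mu(\phi)\,\mathbb E_\nu\big[\Psi_n(q_T^{-1}q_\bullet)\big]\to0 \tag{3.3}$$
for $\phi$ bounded and continuous and $\Psi_n$ tame.

*Step 2: all maxima.* Let $\phi=\prod_\chi\phi_\chi$ be bounded and continuous, and let $f_n$ be arbitrary Borel functions with $|f_n|\le1$. We claim that
$$\mathbb E_\mu\big[\phi(\xi_n)f_n(\mathbf q_n\mathbf c)\big]-\sigma^\mu(\phi)\,\Pi_n(f_n)\to0. \tag{3.4}$$

Cut $[0,n]$ into $K$ nearly equal blocks, separated and flanked by $K+1$ gaps of length $\lfloor\epsilon n\rfloor$. Take $K$ large and then $\epsilon$ small. By Donsker's theorem and Lemma 2.5, the $T_\chi$ lie in distinct blocks with probability close to $1$. We treat each injective assignment $\chi\mapsto j_\chi$ separately.

Consider the event that each $T_\chi$ lies in block $j_\chi$. By Donsker's theorem, its indicator is close in $L^1$, for both walks, to a bounded Lipschitz function $\Theta$ of the $\mathfrak a$-paths inside the blocks. Here each path is taken relative to its starting point and divided by $\sqrt n$. For fixed $K$, the error can be made arbitrarily small by choosing $\epsilon$ and $\Theta$.

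On this event, $\xi_n^\chi$ differs by $o(1)$ in probability from the analogous variable of block $j_\chi$. Indeed, the other steps contribute exponentially small terms.

Let $w^j$ be the $Q$-path in block $j$, translated on the left as follows. If $j=j_\chi$, it takes the value $c_\chi^{-1}$ at the maximum of $\chi$ in that block. Otherwise it starts at $e$. Let $b_j,b'_j$ be its initial and final values, and let $\zeta_0,\dots,\zeta_K$ be the increments over the gaps. The paths $w^j$ and the $\zeta_j$ are independent. On our event, $\mathbf q_n\mathbf c$ is a function of
$$\zeta_0b_1^{-1},\quad b_1'\zeta_1b_2^{-1},\quad\dots,\quad b_K'\zeta_K .$$

Integrate $f_n$ over the $\zeta_j$. By Lemma 2.2(ii), the result is a tame function of the paths $w^j$. It changes uniformly by $o(1)$ if the $\zeta_j$ are sampled from the $\nu$-walk instead. The function $\Theta$ is tame as well. We may therefore replace the blocks one at a time, by (3.3) for $j=j_\chi$ and by Lemma 3.1 for the others. Undoing the approximations for the $\nu$-walk gives (3.4).

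*Step 3: total variation in $\xi_n$.* Condition on all the $s_i$, and on all the $x_i$ except $x_{T_\chi+1}$. Write $\xi_n^\chi=\xi''x^\chi_{T_\chi+1}\xi'$, where $\xi'$ collects the later steps and is tight. Multiplying $\xi_n^\chi$ on the right by $z\in N_\chi$ amounts to multiplying $x_{T_\chi+1}$ on the right by $\xi'z\xi'^{-1}$. This leaves $\mathbf q_n$ and the other components of $\xi_n$ unchanged.

For $\mu_Q$-almost every $s$, the conditional law of $x$ given $s$ has a density, on which translations act continuously in $L^1$. The law of $s_{T_\chi+1}$ converges in total variation to a measure absolutely continuous with respect to $\mu_Q$. Hence
$$\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \sup_{\|z\|\le\eta}\big\|\mathrm{Law}(\xi_nz,\mathbf q_n)-\mathrm{Law}(\xi_n,\mathbf q_n)\big\|_1=0 .$$
In particular, translations act continuously on $\sigma^\mu$ in total variation, so $\sigma^\mu$ is absolutely continuous.

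We may thus convolve both measures, in the first variable, with a continuous density $\psi$ of product form and small support. For each $y$, apply (3.4) with $\phi(\xi)=\psi(\xi^{-1}y)$. Tightness and dominated convergence in $y$ complete the proof. ∎

### 3.3. Angular laws and the mass function

If $B\subset N_\chi$ is $Q$-invariant, then $y_n^\chi\in B$ exactly when $\xi_n^\chi\in B$. So Proposition 3.3 proves Theorem 1.2(i), and $\omega_\chi^\mu$ is the restriction of $\sigma_\chi^\mu$ to the invariant sets.

By Lemma 3.2(i), $\sigma_\chi^\nu$ dominates a multiple of the Haar measure near $e$. Since $Q$ contains contractions, an invariant $\sigma_\chi^\nu$-null set is Haar-null, hence $\sigma_\chi^\mu$-null. We can therefore define
$$m_\chi=\frac{d\omega_\chi^\mu}{d\omega_\chi^\nu},\qquad M=\prod_\chi m_\chi\circ y^\chi,\qquad M_n=\min\{M,R_n\}.$$

**Proposition 3.4.** *If $R_n\to\infty$ slowly enough, then $\mu^n\approx M_n\nu^n$ on $\bar G$.*

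*Proof.* The position of the walk is
$$\Gamma(\xi_n,\mathbf q_n)=\big((q_{T_\chi}\cdot\xi_n^\chi)_\chi,\ q_n\big),$$
and the value of $M$ there is $\prod m_\chi(\xi_n^\chi)$. Take $R_n$ so slow that its product with the error in Proposition 3.3 for $\nu$ tends to $0$. Then
$$\mu^n\approx\Gamma_*\Big(\bigotimes_\chi\sigma_\chi^\mu\otimes\Pi_n\Big),\qquad M_n\nu^n\approx\Gamma_*\Big(\bigotimes_\chi m_\chi\sigma_\chi^\nu\otimes\Pi_n\Big).$$

We replace the factors one at a time. The difference $\sigma_\chi^\mu-m_\chi\sigma_\chi^\nu\in L^1(N_\chi)$ annihilates all bounded invariant Borel functions. Every invariant element of $L^\infty(N_\chi)$ has such a representative. By the Hahn–Banach theorem, the difference lies in the closed span of the measures $f-c_*f$, with $f\in L^1(N_\chi)$ and $c\in Q$.

Under $\Gamma$, acting by $c$ on $\xi^\chi$ has the same effect as multiplying $q_{T_\chi}$ on the right by $c$. By Proposition 3.3 for $\nu$, the latter changes $\Pi_n$ by $o(1)$. So each $f-c_*f$ contributes $o(1)$. Since $\Gamma_*$ is a contraction, the same holds for the closed span. ∎

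## 4. Asymptotic convergence in the general case

We cut the walk into $L$ blocks and show that, for large $L$, only the images of the blocks in $\bar G$ matter.

It is convenient to work on $\widehat G=E\rtimes H$, which maps onto $G$ and $\bar G$. Fix a linear projection $P$ of $\mathfrak e$ with kernel $\mathfrak d$, and a Borel section $\mathsf s_0:Q\to H$ with $|\mathsf s_0(q)|\lesssim1+|q|$. Then $\mathsf s(yD,q)=P(y)\,\mathsf s_0(q)$ defines a section $\mathsf s:\bar G\to G$.

A sequence $\lambda_k$ of probability measures on $\widehat G$ is *regular* if a variable $\gamma=(y,h)$ with law $\lambda_k$ has the following properties as $k\to\infty$.

**(R1)** $a(h)/\sqrt k$ converges in law to a nondegenerate centered Gaussian, and $\mathbb P(|h|>k^2)\to0$.

**(R2)** $\limsup_k\mathbb P(\log\|y\|>R\sqrt k)=o(R^{-2})$ as $R\to\infty$.

**(R3)** Up to $o(1)$ in total variation, $\gamma=\gamma'v\gamma''$. Here $\gamma'$ is tight, and $v$ is uniform in a fixed cube of $\mathfrak e$ and independent of $(\gamma',\gamma'')$.

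**Proposition 4.1.** *Let $\lambda_k$ be regular, with images $\lambda_k^G$ in $G$ and $\bar\lambda_k$ in $\bar G$. Then*
$$\lim_{L\to\infty}\ \limsup_{k\to\infty}\ \big\|(\lambda_k^G)^{*L}-(\mathsf s_*\bar\lambda_k)^{*L}\big\|_1=0 .$$

We may assume that $D$ is nontrivial. The proof requires three lemmas.

### 4.1. The Jacobian of a long product

Use linear coordinates on $\mathfrak e$ adapted to (2.1), and let $\mathrm{vol}$ be the standard volume form. A polynomial differential form has *weight* $\beta$ if $\Delta_A^*$ multiplies it by $e^{\beta(A)}$ for all $A$.

A *word* $(\chi_1,\dots,\chi_r)$ in $\mathcal R$ defines a multiplication map $\mathsf m:E_{\chi_1}\times\dots\times E_{\chi_r}\to E$. Since the $E_\chi$ generate $E$, some words are *full*, meaning that $\mathsf m$ is a submersion somewhere. Then $\mathsf m^*$ is injective on polynomial forms.

Expand $\mathsf m^*\mathrm{vol}$ into monomials in the coordinates and their differentials. In each factor $E_{\chi_i}$ which it involves, a monomial has a weight on the ray of $\chi_i$. The ordered list $(\beta_1,\dots,\beta_l)$ of these nonzero weights is called a *type*. The degree of $\mathsf m$ is bounded independently of the word, so there are finitely many types in all.

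For a continuous path $w:[0,1]\to\mathfrak a$, define
$$W(w)=\max\Big\{\sum_i\beta_i(w(t_i)):\ (\beta_i)\text{ a type},\ \ 0\le t_1\le\dots\le t_l\le1\Big\}.$$
Let $W'(w)$ be the same maximum, under the constraint that two weights on different rays receive the same time. We use the convention $\max\emptyset=-\infty$.

**Lemma 4.2.** *For a nondegenerate Brownian motion, $W'(w)<W(w)$ almost surely.*

*Proof.* By compactness, it suffices to show that no maximizer for $W$ satisfies the constraint. In a maximizer, take a maximal group of equal times $t_i=\dots=t_j=t$. Suppose that $t$ sees a cone $O$. Moving the times of this group shows that
$$\beta_i(v_i)+\dots+\beta_j(v_j)\le0\qquad\text{for all }v_i,\dots,v_j\in O.$$
So each of $\beta_i,\dots,\beta_j$ is nonpositive on $O$.

This is impossible for $O=\mathfrak a$. By Lemma 2.5, $t$ is irrational, and in particular $0<t<1$. The sum $\beta=\beta_i+\dots+\beta_j$ is nonzero, since otherwise we could slide the group to a rational time and still have a maximizer.

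Sliding the group also shows that $t$ is a local maximum of $\beta\circ w$. Thus $t$ sees $\{\beta<0\}$, and $\beta_i,\dots,\beta_j$ all lie on the ray of $\beta$. ∎

Let $\Omega$ be the pullback of $\mathrm{vol}$ by the multiplication $E^L\to E$. Decompose it as $\Omega=\sum_{\boldsymbol\beta}\Omega_{\boldsymbol\beta}$, according to the weights $\boldsymbol\beta=(\beta^1,\dots,\beta^L)$ in the $L$ factors. We call $\Omega_{\boldsymbol\beta}$ *basic* if it is pulled back from $(E/D)^L$. For $\mathbf a\in\mathfrak a^L$, put $\boldsymbol\beta(\mathbf a)=\sum_j\beta^j(a_j)$ and
$$W_L(\mathbf a)=\max_{\Omega_{\boldsymbol\beta}\ne0}\boldsymbol\beta(\mathbf a),\qquad W_L'(\mathbf a)=\max_{\Omega_{\boldsymbol\beta}\text{ not basic}}\boldsymbol\beta(\mathbf a).$$

**Lemma 4.3.** *If $w$ is continuous and $a_j=w((j-1)/L)$, then $\liminf_{L\to\infty}W_L(\mathbf a)\ge W(w)$ and $W'_L(\mathbf a)\le W'(w)$.*

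*Proof.* Cut a word into $L$ consecutive pieces, possibly empty. Its multiplication map factors through $E^L$, compatibly with the weights. So if a type is cut into $L$ consecutive groups with sums $\beta^1,\dots,\beta^L$, then $\Omega_{\boldsymbol\beta}\neq0$. The first claim follows by rounding the times $t_i$ to the grid.

For the second, suppose that $\boldsymbol\beta$ cannot be obtained in this way with some group containing weights on different rays. We must show that $\Omega_{\boldsymbol\beta}$ is basic.

Fix $j$, and a root $\psi\in\mathcal R$ whose ray does not contain $\beta^j$. Substitute full words into all factors of $E^L$ except the $j$-th. Into the $j$-th substitute a full word, followed by $\psi$, followed by a full word.

Take a monomial in the pullback of $\Omega_{\boldsymbol\beta}$. By assumption, the factors of the $j$-th group which it involves all lie on one ray, and this ray must contain $\beta^j$. So the monomial does not involve the middle factor $E_\psi$.

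By injectivity, the pullback of $\Omega_{\boldsymbol\beta}$ under the map
$$E\times E_\psi\times E\to E,\qquad(g,x,g')\mapsto gxg'$$
in the $j$-th factor involves neither $x$ nor $dx$. Fixing $g'$, we see that $\Omega_{\boldsymbol\beta}$ is invariant and horizontal for the right action of $g'^{-1}E_\psi g'$ on that factor.

The vectors whose contraction and Lie derivative both kill a given form make up a Lie algebra. Here this algebra contains the ideal of $\mathfrak e$ generated by all such $\mathfrak e_\psi$. At most one ray has been omitted, so this ideal contains $\mathfrak d$. As $j$ was arbitrary, $\Omega_{\boldsymbol\beta}$ is basic. ∎

### 4.2. Removing the commutators

The next lemma is a form of Moser's deformation argument. For related total variation estimates for polynomial maps, see [NP13]. The norm of a polynomial form is the largest absolute value of its coefficients.

**Lemma 4.4.** *Let $v$ be uniform in a fixed cube of $\mathbb R^N$. Let $F^{(k)}:\mathbb R\times\mathbb R^N\to\mathbb R^d$ be polynomial maps of bounded degree, and put $F^{(k)}_s=F^{(k)}(s,\cdot)$. Assume that $F_0^{(k)*}\mathrm{vol}\neq0$ and that*
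$$\|F^{(k)*}\mathrm{vol}-F_0^{(k)*}\mathrm{vol}\|=o\big(\|F_0^{(k)*}\mathrm{vol}\|\big)$$
*as forms on $\mathbb R\times\mathbb R^N$. Then the laws of $F_0^{(k)}(v)$ and $F_1^{(k)}(v)$ are asymptotic in total variation.*

*Proof.* We drop the index $k$. The coefficients of $F^*\mathrm{vol}$ are the $d\times d$ minors of the Jacobian matrix of $F$. Divide them by $\|F_0^*\mathrm{vol}\|$, and pass to a subsequence along which they converge. The minors containing $\partial_sF$ tend to $0$. Some minor $\det(\partial_iF)_{i\in I}$ tends to a nonzero polynomial $J(v)$.

By Cramer's rule, the equation $\partial_sF+\sum_{i\in I}Y_i\,\partial_iF=0$ defines a time-dependent vector field $Y$. It tends to $0$ in $C^1$, locally uniformly on $[0,1]\times\{J\ne0\}$.

Let $O$ be a relatively compact open subset of the open cube minus $\{J=0\}$. For large $k$, the time-one map $\Phi$ of $Y$ sends $O$ injectively into the cube. Its Jacobian is $1+o(1)$, and $F_1\circ\Phi=F_0$. Since $O$ can have almost full measure, the lemma follows. ∎

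*Proof of Proposition 4.1.* Let $\gamma_j=(y_j,h_j)=\gamma_j'v_j\gamma_j''$, $1\le j\le L$, be independent variables as in (R3). Condition on all the $\gamma_j',\gamma_j''$. Then the $h_j$ are fixed. With $\gamma_j'=(y_j',h_j')$, we have
$$y_j=y_j'\,\big(\mathrm{Ad}(h_j')v_j\big)\,\tilde y_j$$
for fixed elements $\tilde y_j$. Discarding an event of arbitrarily small probability, we may assume that the $\gamma_j'$ stay in a compact set and that $|h_j|\le k^2$.

Put $\Lambda=k+\max_j\|\tilde y_j\|$. By (R2) and a union bound,
$$\frac{\log\Lambda}{\sqrt{Lk}}\to0\quad\text{in probability, as }k\to\infty\text{ and then }L\to\infty. \tag{4.1}$$

In $G$ we have $\mathsf s(\bar\gamma_j)=P(y_j)z_jh_j$, with $z_j\in H\cap E$. By Lemma 2.1(iii), $z_j\in D$ and $\|z_j\|\lesssim k^C$. Write $\mathrm{Ad}(h_1\cdots h_{j-1})=\Delta_{a_j}U_j$ as in Lemma 2.1(ii), and define
$$u_j(s,v)=U_j\Big(\big((1-s)y_j+sPy_j\big)\cdot(sz_j)\Big),\qquad F(s,v)=\prod_{j=1}^L\Delta_{a_j}u_j(s,v).$$
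The two products which we must compare are $F_0(v)h_1\cdots h_L$ and $F_1(v)h_1\cdots h_L$.

With $u=(u_1,\dots,u_L)$, we have
$$F^*\mathrm{vol}=\sum_{\boldsymbol\beta}e^{\boldsymbol\beta(\mathbf a)}\,u^*\Omega_{\boldsymbol\beta}.$$
Modulo $D^L$, the map $u$ does not depend on $s$. So the basic terms cancel in $F^*\mathrm{vol}-F_0^*\mathrm{vol}$.

The map $u$ and the inverse of $u(0,\cdot)$ are polynomial, with coefficients $O(\Lambda^C)$. Their degrees, and the degree of $\Omega$, are bounded independently of $L$. Moreover, distinct $\Omega_{\boldsymbol\beta}$ involve distinct monomials. Hence
$$\|F^*\mathrm{vol}-F_0^*\mathrm{vol}\|\lesssim\Lambda^Ce^{W_L'(\mathbf a)},\qquad\|F_0^*\mathrm{vol}\|\gtrsim\Lambda^{-C}e^{W_L(\mathbf a)}. \tag{4.2}$$
The exponent $C$ depends only on $G$. The implied constants depend on $L$ and on the compact set, but not on $k$.

By (R1), $\mathbf a/\sqrt{Lk}$ converges in law to $(w((j-1)/L))_j$, where $w$ is a nondegenerate Brownian motion whose law does not depend on $L$. Let $\epsilon>0$. By Lemmas 4.2 and 4.3 and by (4.1), there is $\eta>0$ such that, for all large $L$ and then all large $k$,
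$$W_L(\mathbf a)-W_L'(\mathbf a)-2C\log\Lambda\ge\eta\sqrt{Lk}$$
with probability at least $1-\epsilon$.

On this event, the ratio of the two norms in (4.2) tends uniformly to $0$ as $k\to\infty$. By Lemma 4.4, so does the total variation distance between the conditional laws of the two products. Averaging over the conditioning completes the proof. ∎

### 4.3. Proof of Theorems 1.2 and 1.3

Let $\mu,\nu$ be admissible on $G$, with $\mu_Q^n\approx\nu_Q^n$. Their images in $\bar G$ are admissible, and we define $M,M_k$ as in Sect. 3.3. We claim that
$$\lim_{L\to\infty}\ \limsup_{k\to\infty}\ \|\mu^{Lk}-(M_k\nu^k)^{*L}\|_1=0. \tag{4.3}$$
By Proposition 3.4, $\mu^k$ and $M_k\nu^k$ have asymptotically the same image in $\bar G$. In particular the mass of $M_k\nu^k$ tends to $1$. By Proposition 4.1, it suffices to lift both sequences, after normalization, to regular sequences on $\widehat G$.

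*Lifting $\mu^k$.* Let $\hat\mu_0$ be the law of $(v,h)$, where $v$ is uniform in a small cube of $\mathfrak e$, and $h$ is independent and uniform in a small ball of $H$. The map $\widehat G\to G$ is a submersion, so $\mu$ dominates a multiple of the image of $\hat\mu_0$. Lift the rest of $\mu$ by a Borel section which increases lengths at most linearly. We obtain a lift
$$\hat\mu=c\hat\mu_0+(1-c)\hat\mu_1,\qquad c>0,$$
with a finite moment of order $p>2$.

Property (R1) for $\hat\mu^k$ is clear. For (R3), isolate the first step drawn from $\hat\mu_0$, whose index $\theta$ is a geometric variable. By (2.2) and Lemma 2.1(ii),
$$\log(1+\|y\|)\le C\max_{\chi\in\mathcal R}\chi(q_{T_\chi})+o(\sqrt k)\quad\text{in probability}. \tag{4.4}$$
So (R2) follows from Donsker's theorem.

*Lifting $M_k\nu^k$.* Lift $\nu$ in the same way, and weight the walk by $M_k$ at its endpoint. By Proposition 3.3 and the choice of $R_k$, these weights are uniformly integrable, and asymptotically they do not change the law of $\mathbf q_k$. Hence (R1), (4.4) and (R2) persist.

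For (R3), compare the endpoint $g$ with $g'=X_{\theta+1}\cdots X_k$. With probability tending to $1$, the two walks attain each maximum at the same step. Their variables $\xi$ then differ by $o(1)$ in probability, because each $\chi(q_{T_\chi})$ has order $\sqrt k$.

Both variables converge in total variation to $\sigma^\nu$. Approximate $\prod m_\chi$ in $L^1(\sigma^\nu)$ by bounded continuous functions. For $R_k$ slow enough, we get
$$\mathbb E|M_k(g)-M_k(g')|\to0 .$$
The weight $M_k(g')$ does not depend on the variable $v$ in step $\theta$. This gives (R3) and proves (4.3).

*Conclusion.* Since $\mu$ and $\mu^2$ are not mutually singular, the zero-two law [Fog75] gives $\mu^{n+1}\approx\mu^n$. So $\mu^{Lk}$ may be replaced by $\mu^n$ in (4.3), where $k=\lfloor n/L\rfloor$.

Theorem 1.2(i) was proved in Sect. 3.3. Proposition 2.3 provides a Laplacian on $Q$, which we lift to an elliptic left-invariant operator on $G$. The lift is centered, because $E\subset[G,G]$. Now (4.3) with $\nu=p_1$ gives Theorem 1.2(ii). If the root spaces on distinct rays commute, then $\bar G=G$, and Theorem 1.2(iii) is Proposition 3.4.

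The conditions in Theorem 1.3 are necessary, by the definition of the angular laws and because total variation decreases under projections. If they hold, then $M=1$. Thus (4.3) and the zero-two law give $\mu^n\approx\nu^n$. ∎

### 4.4. The distinguished Laplacian

**Corollary 4.5.** *Assume that $\dim N_\chi\le1$ for every $\chi$. If $\mu,\nu$ are symmetric and admissible, and $\mu_Q^n\approx\nu_Q^n$, then $\mu^n\approx\nu^n$.*

*Proof.* If $N_\chi=\mathbb R$, the orbits of $Q$ are $\{0\}$ and the two open half-lines. Since $(y,q)^{-1}=(q^{-1}\cdot y^{-1},q^{-1})$, inversion changes the sign of $y^\chi$. So the angular law of a symmetric measure gives mass $\frac12$ to each half-line. Apply Theorem 1.3. ∎

*Proof of Theorem 1.5.* For $G=S$, the roots are the positive restricted roots, $E=N$ and $Q=A$. By Theorem 1.1, we may take $p_t=\widetilde h_t$.

The algebra $\mathfrak n$ is generated by the simple root spaces. Hence $\mathfrak d$ is the sum of the root spaces whose root is not a multiple of a simple root. The nontrivial groups $N_\chi$ are therefore the groups $\exp(\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha})$ with $\alpha$ simple. If $\mathbb X$ is split, they have dimension one, and Corollary 4.5 applies.

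Assume that $\mathbb X$ is not split. Every indivisible root is conjugate to a simple one, and $\mathfrak g_{2\alpha}=[\mathfrak g_\alpha,\mathfrak g_\alpha]$. So some simple root satisfies $\dim\mathfrak g_\alpha\ge2$. Let $\mu$ be the law of
$$\exp(A/2)\,\exp(Y)\,\exp(A/2),$$
where $A\in\mathfrak a$ and $Y\in\mathfrak n$ are independent nondegenerate centered Gaussian vectors, and $A$ has covariance $2I$. This measure is symmetric and admissible.

Given the $\mathfrak a$-steps, the $\mathfrak g_\alpha$-component of the walk is a centered Gaussian vector, with covariance proportional to that of the component $Y_\alpha$ of $Y$. Its direction is an $A$-invariant function, and has the law of $Y_\alpha/\|Y_\alpha\|$ for every $n$.

Since $\dim\mathfrak g_\alpha\ge2$, this law changes with the covariance of $Y_\alpha$. We thus obtain two measures with different angular laws. By Theorem 1.3, at most one of them satisfies $\mu^n\approx\widetilde h_n$. ∎
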